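\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[margin=1.2in]{geometry}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mm}{\mathcal{M}^-}
\newcommand{\Mp}{\mathcal{M}^+}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Explicit error estimates]{Explicit error estimates for approximations of nonconvex parabolic equations, with and without uniform ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

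\begin{abstract}
We prove that $\delta$-viscosity solutions of fully nonlinear uniformly parabolic equations converge with an exponent that depends on neither the dimension nor the ellipticity constants. In regular domains the error for $C^{0,\gamma}$ solutions is $O(\delta^\gamma)$ for every $\gamma<1/3$, which is optimal for these $\gamma$. We also remove uniform ellipticity: for degenerate Isaacs equations with Lipschitz coefficients in $n$ space dimensions the error is $O(\delta^{\gamma/(4n+9)})$. The same rates hold for monotone finite difference schemes. No convexity is assumed.
\end{abstract}
\maketitle

\section{Introduction}
We study approximations of the equation
\begin{equation}\label{eq:main}
u_t-F(z,u,Du,D^2u)=0\quad\text{in }U=\Omega\times(0,T],
\end{equation}
where $z=(x,t)$ and $\Omega\subset\rr^n$ is open. We consider two classes of nonlinearities. The first is defined in terms of the Pucci operators $\mathcal M^\pm$ with constants $0<\lambda\le\Lambda$:
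\begin{enumerate}
\item[(F1)] $F=F(X)$ depends only on the Hessian, and $\Mm(Y)\le F(X+Y)-F(X)\le\Mp(Y)$ for all symmetric matrices $X,Y$.
\end{enumerate}
The second allows degeneracy. With $d_p$ the parabolic distance, we ask that for some $L$:
\begin{enumerate}
\item[(F2)] $|F(z,r,p,X)-F(z,r,q,Y)|\le L(|p-q|+\|X-Y\|)$;
\item[(F3)] if $r\ge r'$, $\mu>0$ and $X\xi\cdot\xi-Y\eta\cdot\eta\le\mu|\xi-\eta|^2$ for all $\xi,\eta\in\rr^n$, then
\[
F(z,r,p,X)-F(z',r',p,Y)\le L\mu\, d_p(z,z')^2+L\big(1+\min\{|r|,|r'|\}+|p|\big)d_p(z,z').
\]
\end{enumerate}
Condition (F3) is a form of the usual structure condition of \cite{CIL}. Both (F2) and (F3) hold for every Lipschitz nondecreasing $F(X)$, and in particular under (F1). They also hold for the Isaacs operators
\[
\inf_{a}\sup_{a'}\big\{\tr\big(\sigma\sigma^T X\big)+b\cdot p-cr+f\big\}
\]
whenever $\sigma$, $b$, $c\ge0$ and $f$ are bounded functions of $(a,a',z)$ that are uniformly Lipschitz in $z$ with respect to $d_p$.

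A $\delta$-viscosity solution satisfies the viscosity inequalities only for paraboloids that touch it on a whole cylinder of radius $\delta$; see Definition \ref{def:delta}. Turanova \cite{T} proved that, under (F1), H\"older continuous $\delta$-viscosity solutions lie within $C\delta^\alpha$ of the viscosity solution. Her exponent $\alpha>0$ is not explicit. It is built from the $W^{2,\eps}$ exponent of the Pucci operators, and so depends on $n$ and $\Lambda/\lambda$. Our first result removes this dependence. Below, $[\,\cdot\,]_\gamma$ is the parabolic H\"older seminorm on $\overline U$, and throughout the paper $\gamma,\delta\in(0,1]$ and $M\ge1$.

\begin{thm}\label{thm:uniform}
Assume (F1) and let $\Omega$ be bounded. Let $u$ be a viscosity solution and $u_\delta$ a $\delta$-viscosity solution of \eqref{eq:main}, with $[u]_\gamma,[u_\delta]_\gamma\le M$ and $u=u_\delta$ on the parabolic boundary of $U$.
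\begin{enumerate}
\item For every $\alpha\in(0,1/7)$ we have $\|u-u_\delta\|_{L^\infty(U)}\le CM\delta^{\alpha\gamma}$, with $C=C(n,\lambda,\Lambda,T,\alpha)$.
\item If $\gamma<1/3$ and $\Omega$ has an exterior ball of radius $\bar r$ at each boundary point, then
\[
\|u-u_\delta\|_{L^\infty(U)}\le CM\delta^{\gamma},\qquad C=C(n,\lambda,\Lambda,T,\gamma,\bar r).
\]
\end{enumerate}
\end{thm}

The exponent in (2) is the best possible, because an error of that size can already occur in the boundary layer (Remark \ref{rem:sharp}). For Lipschitz solutions, (2) gives every exponent below $1/3$. Our second result dispenses with uniform ellipticity.

\begin{thm}\label{thm:degenerate}
Assume (F2) and (F3), and let $\Omega$ be any open set, possibly $\rr^n$. Let $u$ be a bounded viscosity solution and $u_\delta$ a $\delta$-viscosity solution of \eqref{eq:main}, with $[u]_\gamma,[u_\delta]_\gamma\le M$ and $u=u_\delta$ on the parabolic boundary of $U$. Then
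\[
\|u-u_\delta\|_{L^\infty(U)}\le CM\delta^{\frac{\gamma}{4n+9}},\qquad C=C(n,L,T,\|u\|_{L^\infty}).
\]
\end{thm}

The difficulty in both theorems is to produce a test paraboloid that touches $u_\delta$ on a set of definite size. In \cite{CS1,CS2,T} this is done by showing that $u$ has a second-order expansion outside a set of small Lebesgue measure, and this is where ellipticity enters the exponent. We do not estimate the size of that set. Instead we perturb $u$ by $g(x,Du)$, with $g$ convex. To first order this amounts to taking a supremum of translates of $u$ plus affine functions, so it creates no new Hessians. We let $g$ solve a Monge--Amp\`ere equation whose right-hand side is concentrated near the graph of $Du$. Since the graph is thin, $g$ is small. On the other hand, $g$ is very convex along any piece of the graph that is not flat.

For degenerate equations this idea leads to a version of the Crandall--Ishii theorem of sums with polynomial bounds (Theorem \ref{thm:sums}). For uniformly parabolic equations we combine it with an induction on the number of variables on which $u$ essentially depends.

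Our estimates apply directly to mesh functions. Here is a simplified statement; the full one is Theorem \ref{thm:schemes}.

\begin{thm}\label{thm:schemes intro}
Let $u_h$ solve a monotone scheme on $h\zz^n\times h^2\zz$ that has a fixed stencil and is consistent to order $h$. Suppose that $[u]_\gamma\le M$ and that $u_h$ attains the boundary values of $u$ with a $\gamma$-H\"older modulus, uniformly in $h$. Then, under the respective assumptions on $F$ and $\Omega$, the rates of Theorems \ref{thm:uniform} and \ref{thm:degenerate} hold for $u-u_h$ with $h$ in place of $\delta$.
\end{thm}

Barles and Souganidis \cite{BS} showed that monotone, stable and consistent schemes converge. For convex, possibly degenerate, $F$, explicit rates are due to Krylov \cite{K97,K00}, Barles and Jakobsen \cite{BJ}, and Dong and Krylov \cite{DK}. In particular, \cite{K97} gives $h^{1/3}$ for general monotone schemes and constant coefficients. Without convexity, Caffarelli and Souganidis \cite{CS1,CS2} introduced $\delta$-viscosity solutions and obtained an algebraic rate for uniformly elliptic equations. This was extended to variable coefficients in \cite{T2,K14} and to uniformly parabolic equations by Turanova \cite{T} and Krylov \cite{K15}. The last paper covers Isaacs equations with H\"older coefficients. In all these nonconvex results the exponent is unspecified and depends on the ellipticity.

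For second-order equations that are both degenerate and nonconvex, rates were known in one space dimension \cite{J1} and under special structure \cite{BMZ,J2,GTZ}. The general case is described as open in \cite{BCJ,GTZ}. As far as we know, Theorem \ref{thm:schemes} gives the first rate for it.

We do not know whether Theorem \ref{thm:uniform}(2) extends to $\gamma\ge1/3$, or whether the exponent in Theorem \ref{thm:degenerate} can be made independent of $n$. The constants in Theorem \ref{thm:uniform} come from compactness and are not explicit.

Several of our tools are classical. Suprema of translates generalize the sup-convolutions used since Jensen \cite{Je}. Monge--Amp\`ere barriers for operators with no control on ellipticity go back to Alexandrov and Krylov; see \cite[Chapter 2]{K80}. The idea of working with $Du$ rather than $u$ is central to \cite{CS1,ASS,T}, and our induction is in the spirit of Federer's dimension reduction.

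The paper is organized as follows. Section \ref{sec:prelim} contains definitions and known results. In Section \ref{sec:sums} we prove the quantitative theorem of sums, and in Section \ref{sec:keydeg} we deduce the key estimate for degenerate equations. Sections \ref{sec:margin} and \ref{sec:keyunif} lead to the key estimate for uniformly parabolic equations. Theorems \ref{thm:uniform} and \ref{thm:degenerate} are proved in Section \ref{sec:error}, and schemes are treated in Section \ref{sec:schemes}. The appendix contains the proof of a standard lemma on the Monge--Amp\`ere equation.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
We set $d_p((x,t),(y,s))=(|x-y|^2+|t-s|)^{1/2}$ and $[u]_\gamma=\sup|u(z)-u(z')|/d_p(z,z')^\gamma$. For $z_0=(x_0,t_0)$ let
\[
Q_r(z_0)=B_r(x_0)\times(t_0-r^2,t_0],\qquad \Theta_{z_0}(x,t)=|x-x_0|^2+(t_0-t),
\]
and $Q_r=Q_r(0)$. Note that $\Theta_z-\Theta_{z'}$ is an affine function of $x$. The boundary layer of width $s$ is
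\[
\Gamma_s=\big\{(x,t)\in\overline U:\ \min\{\dist(x,\partial\Omega),\sqrt t\}\le s\big\}.
\]
Thus $\Gamma_0$ is the parabolic boundary, and $Q_s(z)\subset U$ for $z\in\overline U\setminus\Gamma_s$.

A \emph{paraboloid} is a function $c+p\cdot x+mt+\frac12Xx\cdot x$. We say that $\phi$ \emph{touches $v$ from below on $Q_r(z)$} if $\phi\le v$ there and $\phi(z)=v(z)$. Touching from above, and touching on a ball $B_r(x)$ at its center, are defined in the same way. The \emph{flatness} of $u$ on $Q_r(z)$ is
\[
E_u(z,r)=r^{-2}\min\{\|u-P\|_{L^\infty(Q_r(z))}:\ P\text{ a paraboloid}\}.
\]

Recall that $\Mm(X)=\lambda\tr X^+-\Lambda\tr X^-$ and $\Mp(X)=-\Mm(-X)$. Let $\cR$ be the set of paraboloids $R$ with $R_t\le\Mm(D^2R)$. It is a convex cone that contains the affine functions of $x$.

\begin{rem}\label{rem:taylor}
Let $c_0=(2+4n\Lambda)^{-1}$. Suppose a paraboloid $P$ satisfies $P_t-\Mm(D^2P)\le-\mu<0$, and $P-c_0\mu\Theta_z$ touches $\psi$ from below on $Q_r(z)$. Then $R=P-2c_0\mu\Theta_z$ lies in $\cR$, and $R+c_0\mu\Theta_z$ touches $\psi$ from below on $Q_r(z)$.
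\end{rem}

\subsection{Viscosity and $\delta$-viscosity solutions}
As in \cite{T}, a continuous $u$ is a viscosity subsolution of \eqref{eq:main} if $\phi_t\le F(z,\phi,D\phi,D^2\phi)$ at $z\in U$ whenever a smooth $\phi$ touches $u$ from above on some $Q_r(z)$. Supersolutions and solutions are defined accordingly. Results on $\Omega\times(0,T)$ follow from ours by working on $\Omega\times(0,T']$ with $T'<T$. From now on we drop the word ``viscosity''.

In order to include mesh functions and consistency errors, we widen the definition in \cite{T} slightly.

\begin{defn}\label{def:delta}
Let $v:\overline U\to(-\infty,\infty]$ be lower semicontinuous and bounded below, and let $\kappa\ge0$. We call $v$ a \emph{$\delta$-supersolution with defect $\kappa$} if
\[
P_t-F(z,P(z),DP(z),D^2P)\ge-\kappa\big(1+|P_t|+|DP(z)|+\|D^2P\|\big)
\]
whenever $Q_\delta(z)\subset U$ and a paraboloid $P$ touches $v$ from below on $Q_\delta(z)$. If no defect is mentioned, then $\kappa=0$. We define $\delta$-subsolutions symmetrically. A \emph{$\delta$-solution} is both a $\delta$-subsolution and a $\delta$-supersolution.
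\end{defn}

Each of (F1), (F2), (F3) is preserved when $F$ is replaced by $-F(z,-r,-p,-X)$. It therefore suffices to bound $u-v$ from above when $v$ is a $\delta$-supersolution.

\subsection{Known results}
Let $\cU$ be the set of $u\in C(Q_1)$ with $|u|\le1$ that solve $u_t=G(D^2u)$ in the interior of $Q_1$ for some $G$ satisfying (F1). Equations of this type are preserved by rotations, parabolic rescaling, multiplication of $u$ by a positive constant and subtraction of a paraboloid.

\begin{thm}[{\cite[Theorems 4.8 and 4.9]{W}}]\label{thm:wang}
There are $\sigma\in(0,1)$ and $C_*$, depending only on $n,\lambda,\Lambda$, such that every $u\in\cU$ satisfies
$\|Du\|_{C^{0,\sigma}(\overline Q_{3/4})}+\|u_t\|_{C^{0,\sigma}(\overline Q_{3/4})}\le C_*$.
\end{thm}

The usual normalization $G(0)=0$ is not needed here: comparison with paraboloids gives $|G(0)|\le C$, and one may pass to $u-G(0)t$. It follows that every sequence in $\cU$ has a subsequence that converges uniformly on $Q_{3/4}$ together with its first derivatives. By stability, the limit solves an equation of the same type there.

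The next lemma follows from Alexandrov's theory of the Monge--Amp\`ere equation; see the appendix.

\begin{lem}\label{lem:MA}
Let $f\ge0$ be integrable on $\rr^m$, with bounded support. There is a convex $g:\rr^m\to\rr$, with $g(0)=0$ and Lipschitz constant at most $C(\int f)^{1/m}$, that has the following property. If $l\le g$ is affine, $K$ is compact and convex, $f\ge D$ a.e.\ on $K$, and $g-l\le s$ on $K$, then
\[
D|K|^2\le Cs^m .
\]
Here $C$ depends only on $m$.
\end{lem}

\section{A quantitative theorem of sums}\label{sec:sums}
There is no equation in this section. We work in $\rr^d$ with $d\ge2$.

\begin{thm}\label{thm:sums}
Let $u,-v:\rr^d\to[-\infty,\infty)$ be upper semicontinuous and bounded above. Suppose $u(x)-v(y)-\frac12|x-y|^2$ attains a finite maximum $\mathfrak m$ at $(\hat x,\hat y)$, where $|\hat x-\hat y|\le R$. Let $\eps\in(0,1]$ and $r=c\,\eps^{2(d+1)}$. Then there are points $x^*,y^*$, vectors $p,q$ and symmetric matrices $X,Y$ such that
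\[
u(x^*+\zeta)\le u(x^*)+p\cdot\zeta+\tfrac12X\zeta\cdot\zeta,\qquad
v(y^*+\zeta)\ge v(y^*)+q\cdot\zeta+\tfrac12Y\zeta\cdot\zeta\qquad\text{for }|\zeta|<r,
\]
and
\begin{enumerate}
\item $u(x^*)-v(y^*)\ge\mathfrak m-C$;
\item $|x^*-y^*|+|p|+\|X\|+\|Y\|\le C$ and $|p-q|\le C\eps$;
\item $X\xi\cdot\xi-Y\eta\cdot\eta\le2|\xi-\eta|^2+C\eps(|\xi|^2+|\eta|^2)$ for all $\xi,\eta\in\rr^d$.
\end{enumerate}
Here $c=c(d)\in(0,1)$ and $C=C(d,R)$.
\end{thm}

As in the qualitative theory \cite{CIL}, the essential case is the semiconvex one.

\begin{prop}\label{prop:semi}
Let $u,v:\rr^d\to\rr$ be such that $u+|x|^2$ is convex, $v-|x|^2$ is concave, $u\le v$ and $u(0)=v(0)$. Let $\eps\in(0,1]$ and $r=c\,\eps^{2(d+1)}$. There are $x_1,x_2\in B_1$ and quadratic polynomials $P_1,P_2$ such that $P_1$ touches $u$ from above on $B_{r/2}(x_1)$, $P_2$ touches $v$ from below on $B_{r/2}(x_2)$, and
\[
|x_1-x_2|+|DP_1(x_1)-DP_2(x_2)|\le C\eps,\qquad D^2P_1\le D^2P_2+C\eps I .
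\]
The constants $c$ and $C$ depend only on $d$.
\end{prop}

\subsection{Outline}
We may take $u$ convex. We deform $u$ in many small steps, each of which is a supremum of tilted translates, and then slide the result until it touches $v$. Following the contact point backwards, we find all the intermediate functions squeezed between translates of $u$ and $v$. Along this chain the quantity
\[
\Delta(w,x)=r^{-2}\fint_{B_{4r}(x)}\big(w(y)-w(x)\big)\,dy
\]
increases. It is bounded because $v$ is semiconcave, so at some step it increases slowly. The next lemma lets us design the steps so that slow increase forces the function to be nearly quadratic.

\begin{lem}\label{lem:flat}
Let $w$ be convex on $\rr^d$, $\eps\in(0,1]$ and $r\in(0,1/8]$. There are convex functions $g_1,\dots,g_d$ on $\rr^{d}\times\rr$, with $g_i(0)=0$ and Lipschitz constants at most $C\eps^{-1}r^{1/(d+1)}$, such that the following holds. If $x\in B_1$, the functions $l_i\le g_i$ are affine, and
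\[
\Delta(w,x)\le50,\qquad r^{-2}\fint_{B_{4r}(x)}\sum_{i=1}^d(g_i-l_i)\big(y,\partial_iw(y)\big)\,dy\le50,
\]
then $|w-P|\le C\eps r^2$ on $\overline B_r(x)$ for some quadratic polynomial $P$ with $\|D^2P\|\le C$. Here $C=C(d)$.
\end{lem}

We first deduce the proposition and the theorem, and then prove the lemma.

\subsection{Proofs}
\begin{proof}[Proof of Proposition \ref{prop:semi}]
The conclusion is unaffected if we add $|x|^2$ and the same affine function to both $u$ and $v$. So we may assume that $u$ is convex, $v-2|x|^2$ is concave and $0\le u\le v\le2|x|^2$.

\emph{Step 1: the deformation.} Fix an integer $N\ge r^{-2}$, and set $\tau=1/N$ and $w_0=u$. Given a convex $w_j$, let $g^j_1,\dots,g^j_d$ be the functions that Lemma \ref{lem:flat} associates with it. Let $\mathcal A_j$ be the set of $d$-tuples $l$ of affine functions $l_i(y,q)=a_i+p_i\cdot y+h_iq$ with $l_i\le g_i^j$. For such $l$ write $a=\sum a_i$, $p=\sum p_i$ and $h=(h_1,\dots,h_d)$. Then
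\[
a_i\le0,\qquad |p|,|h|\le\eta:=C\eps^{-1}r^{1/(d+1)}=Cc^{1/(d+1)}\eps ,
\]
and some $l\in\mathcal A_j$ has $a=0$. By the choice of $c$, we can make $\eta/\eps$ as small as we wish. Define
\[
T_lw(x)=w(x+\tau h)+\tau(a+p\cdot x),\qquad w_{j+1}=\max_{l\in\mathcal A_j}T_lw_j .
\]
The maximum is attained, since $\mathcal A_j$ is closed and its slopes are bounded, and $w_{j+1}$ is convex.

A composition of $N$ maps $T_l$ sends $u$ to $u(x+\bar h)+\bar p\cdot x+\bar a$, where $|\bar h|,|\bar p|\le\eta$ and $\bar a$ differs from the sum of the terms $\tau a$ by at most $\eta^2$. Since $u$ is nonnegative and has Lipschitz constant at most $C$ on $B_2$, we get
\[
w_N(0)\ge-\eta^2,\qquad w_N\le u+C\eta\ \text{ on }\overline B_1 .
\]
Let $v_\eps=v+\eps|x|^2$. If $\eta/\eps$ is small, the minimum of $v_\eps-w_N$ over $\overline B_1$ is attained at a point $y_N\in B_{1/2}$. As $v_\eps-3|x|^2$ is concave,
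\begin{equation}\label{eq:48}
\Delta(w_N,y_N)\le\Delta(v_\eps,y_N)\le48 .
\end{equation}

\emph{Step 2: following the contact point.} For $j=N-1,\dots,0$, choose $l^j\in\mathcal A_j$ attaining the maximum in $w_{j+1}(y_{j+1})$, and set $y_j=y_{j+1}+\tau h^j$. Then $|y_j-y_N|\le\eta$. The functions $W_j(\xi)=w_j(y_j+\xi)-w_j(y_j)$ satisfy
\begin{equation}\label{eq:chain}
W_{j+1}(\xi)-W_j(\xi)-\tau p^j\cdot\xi=(w_{j+1}-T_{l^j}w_j)(y_{j+1}+\xi)\ge0 .
\end{equation}
We need a better lower bound. Write $l=l^j$, $x=y_{j+1}+\xi$ and $y=y_j+\xi=x+\tau h$, and suppose that $q=Dw_j(y)$ exists. Choose $l'\in\mathcal A_j$ with $l'_i(y,q_i)=g^j_i(y,q_i)$ for all $i$. By convexity,
\[
w_{j+1}(x)\ge T_{l'}w_j(x)\ge w_j(y)+\tau(h'-h)\cdot q+\tau(a'+p'\cdot x).
\]
We subtract $T_lw_j(x)=w_j(y)+\tau(a+p\cdot x)$ and use $|(p'-p)\cdot(x-y)|\le2\tau$ to obtain
\begin{equation}\label{eq:gain}
(w_{j+1}-T_lw_j)(x)\ge\tau\sum_i(g^j_i-l^j_i)(y,q_i)-2\tau^2 .
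\end{equation}
Let
\[
I_j=r^{-2}\fint_{B_{4r}(y_j)}\sum_i(g^j_i-l^j_i)(y,\partial_iw_j(y))\,dy .
\]
Averaging \eqref{eq:chain} and \eqref{eq:gain} over $\xi\in B_{4r}$ gives
\[
\Delta(w_{j+1},y_{j+1})-\Delta(w_j,y_j)\ge\max\{0,\ \tau I_j-2\tau^2r^{-2}\}.
\]
We have $\Delta(w_0,y_0)\ge0$ and $\tau\le r^2$. Hence \eqref{eq:48} yields $\Delta(w_j,y_j)\le48$ for all $j$, and $\sum_j\tau I_j\le50$. So $I_j\le50$ for some $j$. For this $j$, Lemma \ref{lem:flat} provides a quadratic $P$ with $\|D^2P\|\le C$ and $|W_j-P|\le C_1\eps r^2$ on $\overline B_r$.

\emph{Step 3: conclusion.} Summing \eqref{eq:chain} and using the choice of $y_N$, we find vectors $p_-,p_+$ of length at most $\eta$ such that, for $|\xi|\le r$,
\[
u(y_0+\xi)-u(y_0)+p_-\cdot\xi\ \le\ W_j(\xi)\ \le\ v_\eps(y_N+\xi)-v_\eps(y_N)+p_+\cdot\xi .
\]
All three functions vanish at $\xi=0$. The left-hand one, minus $P+16C_1\eps|\xi|^2$, is at least $-C_1\eps r^2$ at $0$ and at most $-3C_1\eps r^2$ for $r/2\le|\xi|\le r$. Its maximum over $\overline B_r$ is therefore attained at some $\xi_1\in B_{r/2}$. Likewise the right-hand one, minus $P-16C_1\eps|\xi|^2$, attains its minimum at some $\xi_2\in B_{r/2}$. This gives touching polynomials at $x_1=y_0+\xi_1$ and $x_2=y_N+\xi_2$. Their Hessians differ by $(64C_1+2)\eps I$, while the points and the gradients differ by at most $C(\eps+\eta+r)\le C\eps$.
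\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sums}]
Let
\[
u^\sharp(z)=\max_x\{u(x)-|x-z|^2\},\qquad v_\sharp(z)=\min_y\{v(y)+|y-z|^2\}.
\]
Since $|x-z|^2+|y-z|^2\ge\frac12|x-y|^2$, we have
\[
u(\hat x)-|\hat x-z|^2-\mathfrak m\le u^\sharp(z)-\mathfrak m\le v_\sharp(z)\le v(\hat y)+|\hat y-z|^2 ,
\]
with equality throughout at $\hat z=(\hat x+\hat y)/2$. Thus $u^\sharp$ and $v_\sharp$ have oscillation at most $C$ on $B_3(\hat z)$. Being semiconvex and semiconcave, they have Lipschitz constants at most $C$ on $B_2(\hat z)$.

Apply Proposition \ref{prop:semi} to $u^\sharp-\mathfrak m$ and $v_\sharp$ at $\hat z$. After decreasing $c$, we may assume that $P_1,P_2$ touch on balls of radius $2r$. Let $p=DP_1(x_1)$, $q=DP_2(x_2)$ and $A_i=D^2P_i$, so that $|p|,|q|\le C$, $A_1\ge-2I$ and $A_2\le2I$. Let $x^*$ and $y^*$ attain the extrema in $u^\sharp(x_1)$ and $v_\sharp(x_2)$. Then $p=2(x^*-x_1)$ and $q=2(x_2-y^*)$, so $|x^*-y^*|\le C$. Also $u(x^*)-v(y^*)\ge u^\sharp(x_1)-v_\sharp(x_2)\ge\mathfrak m-C$.

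For $|\omega|<2r$ and any $\zeta$,
\[
u(x^*+\zeta)\le u^\sharp(x_1+\omega)+|x^*-x_1+\zeta-\omega|^2\le u(x^*)+p\cdot\zeta+\tfrac12A_1\omega\cdot\omega+|\zeta-\omega|^2 .
\]
Define $X$ and $Y$ by
\[
X\zeta\cdot\zeta=\min_\omega\{A_1\omega\cdot\omega+4|\zeta-\omega|^2\},\qquad
Y\zeta\cdot\zeta=\max_\omega\{A_2\omega\cdot\omega-4|\zeta-\omega|^2\}.
\]
The minimizer is $\omega=4(A_1+4I)^{-1}\zeta$, and it satisfies $|\omega|\le2|\zeta|$. This gives the required inequality for $u$ when $|\zeta|<r$. Moreover $X=4A_1(A_1+4I)^{-1}$ has norm at most $4$. The argument for $v$ and $Y$ is symmetric. Finally, (3) follows by taking $\omega=(\xi+\eta)/2$ in both definitions.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flat}]
Suppose $\Delta(w,x)\le50$, pick $q^0\in\partial w(x)$, and let
\[
W(y)=r^{-2}\big(w(x+ry)-w(x)-rq^0\cdot y\big).
\]
This is a nonnegative convex function with mean at most $50$ on $B_4$. Hence $|DW|\le C_1$ on $B_2$, where $C_1=C_1(d)$. With this constant, let $g_i$ be given by Lemma \ref{lem:MA} for
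\[
f_i=\eps^{-(d+1)}\mathbf 1_{\{(y,q):\ y\in B_2,\ |q-\partial_iw(y)|\le2C_1r\}} .
\]
The $g_i$ do not depend on $x$, and they have the stated Lipschitz bound because $\int f_i\le C\eps^{-(d+1)}r$. Now let $x$ and $l_i$ be as in the statement, and put $b=\eps^{(d+1)/2}$.

\emph{Step 1: $\partial_iW$ is within $Cb$ of an affine function in $L^1(B_2)$.} Let
\[
G(y,q)=r^{-2}(g_i-l_i)(x+ry,q^0_i+rq),\qquad Z(y)=(y,\partial_iW(y)).
\]
Then $G\ge0$ is convex and $\fint_{B_2}G(Z)\le C_2:=50\cdot2^d$. Let $K=\{G\le2C_2\}\cap(\overline B_2\times[-C_1,C_1])$. We have $f_i=b^{-2}$ a.e.\ on $(x,q_i^0)+rK$, so Lemma \ref{lem:MA} with $s=2C_2r^2$ gives $|K|\le Cb$.

By Chebyshev's inequality, the projection $K'$ of $K$ to $\rr^d$ has measure at least $|B_2|/2$. Write $K=\{(y,q):y\in K',\ \phi_-(y)\le q\le\phi_+(y)\}$, with $\phi_-$ convex and $\phi_+$ concave. The maximum of the nonnegative concave function $\phi_+-\phi_-$ is at most $d+1$ times its mean, so it is at most $C_3b$. The concave function $\phi_+-C_3b$ thus lies below the convex function $\phi_-$, and we can separate them by an affine function $m_i$. The affine function $\Pi(y,q)=q-m_i(y)$ then satisfies $|\Pi|\le C_3b$ on $K$.

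Choose $y_0\in B_2$ such that $Z_0=Z(y_0)$ has $G(Z_0)\le C_2$. For a.e.\ $y\in B_2$, let $k(y)=\max\{1,G(Z(y))/C_2\}$. By convexity $Z_0+(Z(y)-Z_0)/k(y)\in K$, and hence $|\Pi(Z(y))|\le3C_3b\,k(y)$. Since $k$ has mean at most $2$, we conclude that $\|\partial_iW-m_i\|_{L^1(B_2)}\le Cb$.

\emph{Step 2: the uniform bound.} Write $(m_1,\dots,m_d)(y)=p+Ay$. Then $\|A\|\le C$, because $|DW|\le C_1$. Fix $\varphi\in C_c^\infty(B_2)$ with integral $1$. The identity $\int(\partial_iW\partial_k\varphi-\partial_kW\partial_i\varphi)=0$ and Step 1 give $|A_{ik}-A_{ki}|\le Cb$. So there is a quadratic $P$ with $\|D^2P\|\le C$ and $\|D(W-P)\|_{L^1(B_2)}\le Cb$. By the Sobolev--Poincar\'e inequality, we may choose its constant term so that $\|W-P\|_{L^{d/(d-1)}(B_2)}\le Cb$.

Every convex $\psi$ satisfies $|\psi(y)|\le C\fint_{B_s(y)}|\psi|$. Indeed, the upper bound is Jensen's inequality, and the lower bound follows by averaging $\psi(y)\ge2\psi(y+\xi/2)-\psi(y+\xi)$. For $y\in B_1$ we apply this to $\psi=W-P+C|\cdot-y|^2$ with $s=\sqrt\eps$. H\"older's inequality gives
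\[
|(W-P)(y)|\le Cs^{1-d}b+Cs^2\le C\eps .
\]
Scaling back completes the proof.
\end{proof}

\section{A key estimate for degenerate equations}\label{sec:keydeg}
The following comparison result requires no continuity of $v$.

\begin{prop}\label{prop:keydeg}
Assume (F2) and (F3). Let $u$ be a bounded subsolution of \eqref{eq:main} with $[u]_\gamma\le M$, and let $v$ be a $\delta$-supersolution with defect $\kappa$. If $0<\ell\le1/2$, $\delta\le c\,\ell^{4n+9}$ and $\kappa\le\ell^2$, then
\[
\sup_U(u-v)\le\sup_{\Gamma_{C_1\ell}}(u-v)^++CM\ell^\gamma .
\]
Here $c$ and $C_1$ depend only on $n$, and $C$ depends only on $n$, $L$, $T$ and $\|u\|_{L^\infty}$.
\end{prop}

\begin{proof}
Let $A=M\ell^\gamma\ge\ell$, and let $S$ be the supremum on the right-hand side. We may assume $v\not\equiv\infty$. For $\mu>0$ and $0<\nu\le A$, set
\[
u_\nu=u-\nu\sqrt{1+|x|^2},\qquad v_\mu=v+\mu t .
\]
We claim that $\sup(u_\nu-v_\mu)\le S+C_2A$ if $\mu=C_3A$, for suitable $C_2$ and $C_3$. The proposition then follows by letting $\nu\to0$. Suppose that the claimed inequality fails.

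For $\zeta=(\xi,\tau)\in\rr^{n+1}$, let
\[
\tilde u(\zeta)=A^{-1}u_\nu(\ell\xi,\ell^2\tau),\qquad \tilde v(\zeta)=A^{-1}v_\mu(\ell\xi,\ell^2\tau),
\]
extended by $-\infty$ and $+\infty$ respectively when $(\ell\xi,\ell^2\tau)\notin\overline U$. Wherever it is finite, $\tilde u$ satisfies $|\tilde u(\zeta)-\tilde u(\zeta')|\le1+2|\zeta-\zeta'|$. Because $\nu>0$, the function $\tilde u(\zeta)-\tilde v(\zeta')-\frac12|\zeta-\zeta'|^2$ attains its maximum. Comparing a maximum point $(\zeta,\zeta')$ with $(\zeta',\zeta')$ gives $|\zeta-\zeta'|\le5$.

We apply Theorem \ref{thm:sums} with $d=n+1$ and $\eps=\ell^2$, so that $r=c(n+1)\ell^{4n+8}$, where $c(n+1)$ is the constant of that theorem. Our assumption on $\delta$ then ensures $\delta\le\ell r/2$. In the original variables we obtain $z,z'\in\overline U$ with
\[
d_p(z,z')\le C(n)\ell,\qquad u(z)-v(z')\ge u_\nu(z)-v_\mu(z')>S+(C_2-C(n))A .
\]
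If $C_2$ is large, then $u(z)>v(z')$ and $u(z')-v(z')>S$. Hence $z'\notin\Gamma_{C_1\ell}$, and for large $C_1$ both $Q_\ell(z)$ and $Q_\ell(z')$ lie in $U$.

Write $p=(p',p_0)$ and $q=(q',q_0)$, and let $X',Y'$ be the spatial blocks of $X,Y$. For $\zeta\in Q_{r/2}$ we have $|X\zeta\cdot\zeta-X'\xi\cdot\xi|\le Cr|\tau|$, and similarly for $Y$. So on the corresponding cylinders of radius $r/2$, the two quadratic polynomials may be replaced by paraboloids with time derivatives $p_0-Cr$ and $q_0+Cr$. We use them as test functions. By (F2), and since $r\le\ell^2$ and $\kappa\le\ell^2\le1/4$, we obtain
\begin{align*}
A\ell^{-2}p_0&\le F\big(z,u(z),A\ell^{-1}p',A\ell^{-2}X'\big)+CA,\\
A\ell^{-2}q_0-\mu&\ge F\big(z',v(z'),A\ell^{-1}q',A\ell^{-2}Y'\big)-CA-\mu/4 .
\end{align*}
Now $|p-q|\le C\ell^2$. By (F2) we may replace $q'$ by $p'$, $X'$ by $X'-C\ell^2I$ and $Y'$ by $Y'+C\ell^2I$, at a cost of $CA$. After this replacement, item (3) of Theorem \ref{thm:sums} and (F3) bound the difference of the two values of $F$ by
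\[
CA\ell^{-2}\ell^2+C(1+A\ell^{-1})\ell\le CA .
\]
Subtracting the two inequalities gives $\mu\le CA$, with $C$ independent of $C_3$. This is a contradiction if $C_3$ is large.
\end{proof}

\section{Improvement of the margin}\label{sec:margin}
In this section and the next, constants depend only on $n,\lambda,\Lambda$ and the exponent $\beta$, unless stated otherwise.

Suppose $u+\eta\Theta_0$ touches $v$ from below, with $\eta$ small, and let $V=(v-u)/\eta$. Translating $u$ by $\eta(h,h_0)$ changes $V$, to first order, by $-(h\cdot Du+h_0u_t)$. This motivates the following definitions. We only translate backwards in time.

\begin{defn}
A function $V:Q_1\to[0,\infty]$ is \emph{admissible} if it is lower semicontinuous, $V\ge\Theta_0$ and $V(0)=0$. Given $u$ of class $C^1$, let
\[
\cH_u=\{h\cdot Du+h_0u_t+R:\ h\in\rr^n,\ h_0\le0,\ R\in\cR\}.
\]
A function \emph{has margin $m>0$ on $Q_r(z)$} if it is touched from below on $Q_r(z)$ by $H+m\Theta_z$ for some $H\in\cH_u$.
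\end{defn}

The set $\cH_u$ is a convex cone. It does not change when we subtract a paraboloid from $u$ or multiply $u$ by a positive constant, and it is compatible with rotations and parabolic rescaling.

\begin{prop}\label{prop:margin}
Let $\beta\in(0,1/3)$. If $u\in\cU$, $V$ is admissible and $\rho\in(0,1/4]$, then there are $m>0$ and $Q_\rho(z)\subset Q_{3/4}$ such that $V$ has margin $m$ on $Q_\rho(z)$ and
\[
E_u(z,\rho)\le C\rho^\beta m .
\]
\end{prop}

\subsection{Outline}
For $0\le k\le n$, let $\cU_k$ consist of those $u\in\cU$ that, after a rotation, depend only on $x'=(x_1,\dots,x_k)$. For such $u$ we use these coordinates and set $Ju=(x',D'u)\in\rr^{2k}$, where $D'$ is the gradient in $x'$. For $k=n+1$ we set $\cU_{n+1}=\cU$ and $Ju=u_t\in\rr$.

We prove the proposition for $\cU_k$ by induction on $k$, descending through the scales. At each scale there are two possibilities. If the image of $Ju$ is nearly contained in a hyperplane, then $u$ is nearly a function of fewer variables, and the induction hypothesis improves the ratio of flatness to margin. Otherwise a barrier, set aside at the start, produces the required ratio at once, whatever happened at the earlier scales. The dimension drops out because the graph of $D'u$ has exactly half the dimension of $\rr^{2k}$.

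We need three lemmas. By a \emph{$\theta$-cylinder} we mean a cylinder $Q_\theta(x_1,t_1)\subset Q_{1/2}$ with $t_1\le-\theta$. The \emph{lower limit} of admissible functions $V_j$ is $V(z)=\inf\{\liminf V_j(z_j):z_j\to z\}$, which is again admissible.

\begin{lem}\label{lem:stable}
Let $V$ be the lower limit of admissible functions $V_j$, and let $H_j\to H$ and $u_j\to u$ uniformly on $Q_{1/2}$, with $H_j$ and $u_j$ continuous. Suppose $H+m\Theta_z$ touches $V$ from below on $Q_{2\rho}(z)\subset Q_{3/8}$, where $m>0$. Then, along a subsequence, there are $z_j\to z$ and affine functions $l_j(x)$ such that $H_j+l_j+\frac m2\Theta_{z_j}$ touches $V_j$ from below on $Q_\rho(z_j)\subset Q_{1/2}$. Moreover, $\limsup E_{u_j}(z_j,\rho)\le4E_u(z,2\rho)$.
\end{lem}

\begin{lem}\label{lem:spread}
For each $\theta\in(0,1/4)$ there is $\theta'=\theta'(\theta,n,\lambda,\Lambda)\in(0,1/2)$ with the following property. Let $V\ge0$ be lower semicontinuous on $Q_1$, with $V(0)=0$ and $V\ge s>0$ on some $\theta$-cylinder. Then $R+\theta's\,\Theta_z$ touches $V$ from below on some $Q_{\theta'}(z)\subset Q_1$, for some $R\in\cR$.
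\end{lem}

\begin{lem}\label{lem:dichotomy}
Let $1\le k\le n+1$, and suppose Proposition \ref{prop:margin} holds in $\cU_{k-1}$ for all exponents in $(0,1/3)$. Given $\beta\in(0,1/3)$, there are $\theta,\rho_0\in(0,1/4)$ such that every $u\in\cU_k$ satisfies at least one of the following.
\begin{enumerate}[(a)]
\item For every convex set $K$ with $|K|\le\theta$, there is a $\theta$-cylinder on which $Ju$ takes no value in $K$.
\item Every admissible $V$ has some margin $m$ on some $Q_{\rho_0}(z)\subset Q_1$, with $E_u(z,\rho_0)\le\rho_0^\beta m$.
\end{enumerate}
\end{lem}

\subsection{Proof of Proposition \ref{prop:margin}}
The lemmas are proved after the proposition.

\begin{proof}[Proof of Proposition \ref{prop:margin}]
Functions in $\cU_0$ are constant, so in that class we may take $z=0$ and $m=1$. Let $u\in\cU_k$ with $k\ge1$, and assume the result in $\cU_{k-1}$. Let $\theta,\rho_0,\theta'$ be given by Lemmas \ref{lem:dichotomy} and \ref{lem:spread}, let $\rho_1=\min\{\rho_0,\theta'\}$, and fix $\nu\in(3\beta,1)$.

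\emph{Step 1: the barrier.} If $k=n+1$, let $g(q)=(q-C_*)^2$, with $C_*$ from Theorem \ref{thm:wang}. If $k\le n$, let $g(y,q)=g_0(y,q)+|q|^2$ on $\rr^k\times\rr^k$, where $g_0$ is given by Lemma \ref{lem:MA} for
\[
f(y,q)=|q-D'u(y)|^{-k\nu}\,\mathbf 1_{\{|y|\le3/4,\ |q-D'u(y)|\le2C_*^2\}} .
\]
Since $\nu<1$, we have $\int f\le C$. In both cases $\Phi=g(Ju)+\Theta_0$ is continuous, with $|\Phi|\le C$ on $\overline Q_{3/4}$.

For $z\in Q_{3/4}$, let $l_z$ be a supporting affine function of $g$ at $Ju(z)$. When $k\le n$ we take the sum of supporting functions of $g_0$ and $|q|^2$. Then $l_z(Ju)\in\cH_u$; for $k=n+1$ this uses $u_t\le C_*$. Therefore
\begin{equation}\label{eq:Phi}
\Phi=H_z+(g-l_z)(Ju)+\Theta_z\qquad\text{for some }H_z\in\cH_u .
\end{equation}
The middle term is nonnegative and vanishes at $z$.

\emph{Step 2: the iteration.} Let $a_j=a/(j+1)$, with $a>0$ small. We construct nested cylinders $Q_{r_j}(z_j)\subset Q_{3/4}$ and numbers $m_j>0$, with $r_0=1/4$ and $\rho_1\le r_{j+1}/r_j\le1/2$, such that
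\begin{equation}\label{eq:invariant}
V-a_j\Phi\ \text{ has margin }m_j\text{ on }Q_{r_j}(z_j),\qquad E_u(z_j,r_j)\le C_1r_j^\beta m_j .
\end{equation}
This will prove the proposition. Indeed, by \eqref{eq:Phi} the function $V$ itself has margin $m_j$ on $Q_{r_j}(z_j)$. If $r_{j+1}<\rho\le r_j$, we may then take $z=z_j$, $m=m_j$ and $C=C_1\rho_1^{-3}$.

To start, let $z_0$ minimize $V-a\Phi-\frac12\Theta_0$ over $\overline Q_{3/4}$. Then $\Theta_0(z_0)\le Ca$, so $z_0\in Q_{1/4}$ if $a$ is small. Thus \eqref{eq:invariant} holds for $j=0$ with $m_0=1/2$, provided $C_1\ge64$.

Assume \eqref{eq:invariant} for some $j$, and write $r=r_j$, $b=E_u(z_j,r)$, $l=l_{z_j}$ and $e_j=a_j-a_{j+1}\ge a(j+2)^{-2}$. By \eqref{eq:Phi}, there is $H\in\cH_u$ such that
\begin{equation}\label{eq:release}
V-a_{j+1}\Phi-H\ge e_j(g-l)(Ju)+(m_j+e_j)\Theta_{z_j}\quad\text{on }Q_r(z_j),
\end{equation}
and both sides vanish at $z_j$.

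If $b>0$, let $P$ attain the minimum in $E_u(z_j,r)$. When $k\le n$ we may take $P=P(x')$, by freezing the other variables at their values at $z_j=(x_j,t_j)$. Then
\[
\tilde u(\xi,\tau)=(br^2)^{-1}(u-P)(x_j+r\xi,\,t_j+r^2\tau)
\]
belongs to $\cU_k$. We distinguish three cases.

\emph{Case 1: $b\le r^{1/3}$.} Take $z_{j+1}=z_j$, $r_{j+1}=r/2$ and $m_{j+1}=e_j$. The flatness on the new cylinder is at most $4b$, so
\begin{equation}\label{eq:reset}
E_u(z_{j+1},r_{j+1})\le C(j+2)^2r^{\nu/3}m_{j+1}.
\end{equation}

\emph{Case 2: $b>r^{1/3}$ and $\tilde u$ satisfies (b).} The left-hand side of \eqref{eq:release}, rescaled to $Q_1$ and divided by $m_jr^2$, is admissible. By (b), $V-a_{j+1}\Phi$ has a margin $m_{j+1}=m_jm$ on a subcylinder of radius $r_{j+1}=\rho_0r$. The flatness of $u$ there is at most $b\rho_0^\beta m\le C_1r_{j+1}^\beta m_{j+1}$. So \eqref{eq:invariant} holds for $j+1$.

\emph{Case 3: $b>r^{1/3}$ and $\tilde u$ satisfies (a).} We claim that there is $s>0$ such that
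\begin{equation}\label{eq:claim}
(g-l)(Ju)\ge s\ \text{ on a rescaled $\theta$-cylinder in }Q_{r/2}(z_j),\qquad br^2\le Cr^{\nu/3}s .
\end{equation}
If $k=n+1$, take $s=(\theta b/2)^2$. The set $\{g-l\le s\}$ is an interval of length $\theta b$, and $J\tilde u=(u_t-P_t)/b$. So (a) gives the first assertion, and $br^2/s\le Cr^{5/3}$.

Now let $k\le n$. Theorem \ref{thm:wang} applied to $u$ gives $br\le C_*$. Applied to $\tilde u$, it shows that on $Q_{r/2}(z_j)$ the map $Ju$ takes values in the convex set
\[
\mathcal B=\{(y,q):\ |y-x_j'|\le r/2,\ |q-D'P(y)|\le C_*br\},
\]
and that $f\ge(2C_*br)^{-k\nu}$ on $\mathcal B$. Let $K=\mathcal B\cap\{g-l\le s\}$. The term $|q|^2$ in $g$ and Lemma \ref{lem:MA} give, respectively,
\[
|K|\le Cr^ks^{k/2}\qquad\text{and}\qquad|K|\le Cs^k(br)^{k\nu/2}.
\]
The affine map that sends $Ju$ to $J\tilde u$ has Jacobian $(br^2)^{-k}$. Hence the image of $K$ has measure at most $\theta$ if
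\[
s=c\,r^2\max\{b^2,\ b(br)^{-\nu/2}\}
\]
with $c$ small, and (a) gives the first assertion in \eqref{eq:claim}. For the second, we consider the cases $b\ge r^{-1/3}$ and $b\le r^{-1/3}$ and find
\[
br^2/s=c^{-1}\min\{b^{-1},(br)^{\nu/2}\}\le c^{-1}r^{\nu/3}.
\]
This proves the claim.

We now apply Lemma \ref{lem:spread} to the rescaled left-hand side of \eqref{eq:release}. It shows that $V-a_{j+1}\Phi$ has margin $m_{j+1}=\theta'e_js/r^2$ on a subcylinder of radius $r_{j+1}=\theta'r$. The flatness there is at most $b/\theta'^2$, so \eqref{eq:reset} holds again.

The constant in \eqref{eq:reset} does not depend on $C_1$ or $j$. Since $r\le2^{-j}$, $r_{j+1}\ge\rho_1r$ and $\nu/3>\beta$, we can fix $C_1$ so large that \eqref{eq:reset} implies \eqref{eq:invariant} for $j+1$, for every $j$. This completes the construction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stable}]
Pass to a subsequence with points $\bar z_j\to z$ such that $V_j(\bar z_j)\to V(z)$. Let $z_j$ minimize $V_j-H_j-\frac m2\Theta_{\bar z_j}$ over $\overline Q_{3\rho/2}(\bar z_j)$. The minimum is at most $o(1)$. Any limit point $z'$ of the $z_j$ therefore lies in $Q_{2\rho}(z)$ and satisfies
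\[
\tfrac m2\Theta_z(z')\le(V-H-\tfrac m2\Theta_z)(z')\le0 .
\]
Hence $z_j\to z$, and $Q_\rho(z_j)\subset Q_{3\rho/2}(\bar z_j)$ for large $j$. Since $\Theta_{\bar z_j}-\Theta_{z_j}$ is affine in $x$, the first assertion follows. For the second, test $E_{u_j}(z_j,\rho)$ with the paraboloid that is optimal for $E_u(z,2\rho)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:spread}]
Let $Q_\theta(x_1,t_1)$ be the given cylinder. Set $t_2=t_1-\theta^2/2$ and $y(t)=x_1t/t_2$, so that $|y'|\le1/(2\theta)$. For $t_2\le t\le0$ let
\[
\phi=\theta^2/4-|x-y(t)|^2,\qquad\psi=e^{-A(t-t_2)}(\phi^+)^2\le1 .
\]
Where $\phi>0$, we have $D^2(\phi^2)=8(x-y)\otimes(x-y)-4\phi I$. So, for large $A=A(\theta,n,\lambda,\Lambda)$,
\[
e^{A(t-t_2)}\big(\psi_t-\Mm(D^2\psi)\big)\le-A\phi^2+C\phi-2\lambda\theta^2\le-\lambda\theta^2 .
\]
Let $z$ minimize $V-s\psi$ over $\overline B_{3/4}\times[t_2,0]$. Comparison with the origin gives $\psi(z)\ge\psi(0)>0$ and $V(z)<s$. The set $\{\psi>0\}$ lies in $\{|x|<1/2\}$, and its part with $t\le t_1$ lies in $Q_\theta(x_1,t_1)$, where $V\ge s$. So the time coordinate of $z$ exceeds $t_1$.

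For small $\theta'$, the cylinder $Q_{\theta'}(z)$ is thus contained in $\{\phi>0,\ t>t_2\}$. On it, $s\psi$ plus a constant touches $V$ from below, and $\psi$ is smooth with derivatives bounded in terms of $\theta,n,\lambda,\Lambda$. After decreasing $\theta'$, Taylor's formula and Remark \ref{rem:taylor} give the conclusion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dichotomy}]
Fix $\beta'\in(\beta,1/3)$. Choose $\rho_0\le1/16$ with $10C'\rho_0^{\beta'}\le\rho_0^\beta$, where $C'=C'(n,\lambda,\Lambda,\beta')$ is the constant that appears below.

Suppose no $\theta$ works. Then for $\theta=1/j$ there is $u_j\in\cU_k$ for which (a) fails with a set $K_j$ and (b) fails with a function $V_j$. After rotating and passing to a subsequence, $u_j\to u$ in $C^1(Q_{3/4})$. Let $V$ be the lower limit of the $V_j$.

Every point of $Ju(Q_{1/2})$ is a limit of points of $K_j$. Since the $K_j$ are convex and $|K_j|\to0$, the set $Ju(Q_{1/2})$ cannot contain the vertices of a nondegenerate simplex. If $k=n+1$, this says that $u_t$ is constant on $Q_{1/2}$, and we let $P=tu_t$. If $k\le n$, it says that $h\cdot D'u=a+p\cdot x'$ on $Q_{1/2}$ with $(h,p)\ne0$. Necessarily $h\ne0$, and we may normalize and rotate so that $h=e_k$. We then let
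\[
P=ax_k+\tfrac12p_kx_k^2+x_k\sum_{i<k}p_ix_i ,
\]
so that $\partial_k(u-P)=0$. In both cases $|P|\le C$ by Theorem \ref{thm:wang}. Thus the restriction of $u-P$ to $Q_{1/2}$, rescaled to $Q_1$ and divided by a constant $C(n,\lambda,\Lambda)$, lies in $\cU_{k-1}$.

By hypothesis, $V$ is touched from below on some $Q_{2\rho_0}(z)\subset Q_{3/8}$ by $H+m\Theta_z$, where $H\in\cH_u$ and $E_u(z,2\rho_0)\le C'\rho_0^{\beta'}m$. Let $H_j\in\cH_{u_j}$ have the same coefficients as $H$. By Lemma \ref{lem:stable}, for some large $j$ the function $V_j$ has margin $m/2$ on $Q_{\rho_0}(z_j)$, and
\[
E_{u_j}(z_j,\rho_0)\le5C'\rho_0^{\beta'}m\le\rho_0^\beta\,m/2 .
\]
This contradicts the choice of $V_j$.
\end{proof}

\section{A key estimate for uniformly parabolic equations}\label{sec:keyunif}
We can now bound how strictly a solution may touch a $\delta$-supersolution.

\begin{prop}\label{prop:keyunif}
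Assume (F1) and let $\beta\in(0,1/3)$. There is $C_0\ge1$ with the following property. Let $v$ be a $\delta$-supersolution of \eqref{eq:main}, and let $w$ be a bounded solution in $Q_r(z)\subset U$, where $r\ge C_0\delta$. If $R\in\cR$, $m>0$ and $w+R+m\Theta_z$ touches $v$ from below on $Q_r(z)$, then
\[
m\le C_0(\delta/r)^\beta E_w(z,r).
\]
\end{prop}

\begin{proof}
We call data $(w,R,m,z,r)$ as in the statement, but with no lower bound on $r$, a \emph{contact} of radius $r$ and ratio $\eta=m/E_w(z,r)\in(0,\infty]$. Given $b>0$ with $b\ge E_w(z,r)$, and an optimal paraboloid $P$, we normalize the contact by rescaling
\[
\frac{w-P}{br^2}\qquad\text{and}\qquad\frac{v-P-R}{br^2}
\]
from $Q_r(z)$ to $Q_1$. This gives $\tilde u\in\cU$ and $\tilde v$ such that $\tilde u+(m/b)\Theta_0$ touches $\tilde v$ from below on $Q_1$.

\emph{Step 1: there are $\rho,\eta_0\in(0,1)$ such that a contact of radius $r$ and ratio $\eta\le\eta_0$ yields a contact of radius $\rho r$ and ratio at least $\rho^{-\beta}\eta$.}

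Fix $\beta'\in(\beta,1/3)$ and $\rho\le1/16$ with $10C'\rho^{\beta'}\le\rho^\beta$, where $C'$ is the constant below. Suppose the assertion fails for a sequence of operators, functions $v$ and contacts with ratios $\eta_j\to0$. Normalize them with $b=E_w(z,r)$ to obtain $u_j\in\cU$ and $v_j$. The functions $V_j=(v_j-u_j)/\eta_j$ are admissible. We may assume that $u_j\to u$ in $C^1(Q_{3/4})$, and we let $V$ be the lower limit of the $V_j$.

Apply Proposition \ref{prop:margin} on $Q_{1/2}$. It gives $H=h\cdot Du+h_0u_t+R'\in\cH_u$ and $m'>0$ such that $H+m'\Theta_{z'}$ touches $V$ from below on some $Q_{2\rho}(z')\subset Q_{3/8}$, with $E_u(z',2\rho)\le C'\rho^{\beta'}m'$. Since $h_0\le0$, the translates
\[
u_j^*(x,t)=u_j(x+\eta_jh,\,t+\eta_jh_0)
\]
are defined on $Q_{1/2}$ for large $j$. By Theorem \ref{thm:wang}, $H_j=(u_j^*-u_j)/\eta_j+R'$ converges uniformly to $H$ there. Lemma \ref{lem:stable} now shows that, for some large $j$,
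\[
u_j^*+\eta_j(R'+l_j)+\tfrac12\eta_jm'\,\Theta_{z_j}
\]
touches $v_j$ from below on $Q_\rho(z_j)$, and that $E_{u_j^*}(z_j,\rho)\le5C'\rho^{\beta'}m'\le\rho^\beta m'/2$.

When we undo the normalization, $u_j^*$ becomes a translate of $w$ plus an affine function of $x$, which is again a solution. We have found a contact of radius $\rho r$ and ratio at least $\rho^{-\beta}\eta_j$, a contradiction.

\emph{Step 2: a contact of ratio $\eta>\eta_0$ has radius $r\le C_2\delta$.}

Normalize with $b=m/\eta_0$. Since $R\in\cR$, condition (F1) shows that $v-R$ is a $\delta$-supersolution in $Q_r(z)$. Hence $\tilde v$ is a $(\delta/r)$-supersolution of the equation solved by $\tilde u$.

We apply Proposition \ref{prop:keydeg} in $Q_{1/2}$ to $\tilde u+\eta_0/16$ and $\tilde v$, with $\gamma=1$ and $M\le C$. If $C_1\ell\le1/4$, then $\Theta_0\ge1/16$ in the boundary layer of width $C_1\ell$, so $\tilde u+\eta_0/16\le\tilde v$ there. Evaluating at the origin, we get $\eta_0/16\le C\ell$ whenever $\delta/r\le c\,\ell^{4n+9}$. For a fixed small $\ell$ the first inequality is false, so $\delta/r$ is bounded below.

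\emph{Step 3: conclusion.} Let $C_0>C_2$. By Step 2, the given contact has ratio $\eta\le\eta_0$. Apply Step 1 until the ratio first exceeds $\eta_0$, say $i\ge1$ times. Then $\rho^{-(i-1)\beta}\eta\le\eta_0$, and $\rho^ir\le C_2\delta$ by Step 2. Therefore $\eta\le\eta_0(C_2\delta/(\rho r))^\beta$.
\end{proof}

\section{Error estimates}\label{sec:error}
Theorem \ref{thm:uniform} follows from a one-sided statement in which $v$ need not be continuous.

\begin{thm}\label{thm:onesided}
Assume (F1) and let $\Omega$ be bounded. Let $u$ be a solution of \eqref{eq:main} with $[u]_\gamma\le M$, and let $v$ be a $\delta$-supersolution. In cases (1) and (2) of Theorem \ref{thm:uniform} respectively, and with the same dependence of the constants,
\begin{align}
\sup_U(u-v)&\le\sup_{\Gamma_{C\delta^\alpha}}(u-v)+CM\delta^{\alpha\gamma},\label{eq:one1}\\
\sup_U(u-v)&\le\sup_{\Gamma_{C\delta}}(u-v)+CM\delta^{\gamma}.\label{eq:one2}
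\end{align}
\end{thm}

\begin{proof}
We use that $E_u(z,r)\le2Mr^{\gamma-2}$ whenever $Q_r(z)\subset U$. We may assume that the maxima below are finite, since otherwise there is nothing to prove.

For \eqref{eq:one1}, let $\beta=2\alpha/(1-\alpha)<1/3$ and $\ell=C_0\delta^\alpha$. Suppose that $\mu>0$ and that $u-v-\mu t$ attains its maximum over $\overline U$ at some $z\notin\Gamma_\ell$. By Remark \ref{rem:taylor}, $u+R+c_0\mu\Theta_z$ touches $v$ from below on $Q_\ell(z)$ for some $R\in\cR$. Proposition \ref{prop:keyunif} gives
\[
\mu\le CM(\delta/\ell)^\beta\ell^{\gamma-2}\le C_1M\delta^{\alpha\gamma}.
\]
So for $\mu=2C_1M\delta^{\alpha\gamma}$ the maximum is attained in $\Gamma_\ell$, and \eqref{eq:one1} follows.

For \eqref{eq:one2}, fix $\beta\in(\gamma,1/3)$ and let $a=\beta-\gamma$. Write $d(x)=\dist(x,\partial\Omega)$ and $s(x,t)=\min\{d(x),\sqrt t\}$. On the compact set $D=\{z\in\overline U:s(z)\ge\delta\}$ consider
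\[
\psi(x,t)=AM\delta^\beta\big(d(x)^{-a}+t^{-a/2}-Bt\big),
\]
where $A$ and $B$ are chosen below. We have $|\psi|\le(2+BT)AM\delta^\gamma$. Let $u+\psi-v$ attain its maximum over $D$ at $z_0=(x_0,t_0)$, and put $s_0=s(z_0)$. It suffices to show that $s_0\le C\delta$.

Let $B_{\bar r}(y)$ be the exterior ball at a boundary point nearest to $x_0$. Then $d(x)\le|x-y|-\bar r$ in $\Omega$, with equality at $x_0$. Replacing $d(x)$ by $|x-y|-\bar r$ in $\psi$, we obtain a smooth function $\tilde\psi\le\psi$ that agrees with $\psi$ at $z_0$. At $x_0$, with $d=d(x_0)$,
\[
\Mm\big(D^2(|x-y|-\bar r)^{-a}\big)\ge\lambda a\,d^{-a-2}-n\Lambda a\,\bar r^{-1}d^{-a-1}\ge\tfrac12\lambda a\,d^{-a-2}-B ,
\]
if $B=B(n,\lambda,\Lambda,a,\bar r)$ is large. Hence
\[
\tilde\psi_t-\Mm(D^2\tilde\psi)\le-\mu\ \text{ at }z_0,\qquad\mu:=cAM\delta^\beta s_0^{-a-2}.
\]
For $\theta\le1/2$, the function $\tilde\psi$ differs from its Taylor paraboloid at $z_0$ by at most $C\theta\mu\,\Theta_{z_0}$ on $Q_{\theta s_0}(z_0)$. Fix $\theta$, independently of $A$, so that $C\theta\le c_0$.

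Suppose $\theta s_0\ge C_0\delta$. Then $Q_{\theta s_0}(z_0)\subset D$, and Remark \ref{rem:taylor} and Proposition \ref{prop:keyunif} give
\[
c_0\mu\le2C_0M\Big(\frac{\delta}{\theta s_0}\Big)^\beta(\theta s_0)^{\gamma-2}=CM\delta^\beta s_0^{-a-2}.
\]
This is false if $A$ is large. Thus $s_0\le C_0\delta/\theta$, as required.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:uniform} and \ref{thm:degenerate}]
The hypotheses imply $|u-u_\delta|\le2Ms^\gamma$ on $\Gamma_s$ for every $s$. Theorem \ref{thm:uniform} now follows from Theorem \ref{thm:onesided} and the symmetry noted after Definition \ref{def:delta}. For Theorem \ref{thm:degenerate} we use Proposition \ref{prop:keydeg} with $\ell=(\delta/c)^{1/(4n+9)}$. If $\ell>1/2$ the estimate is trivial, because $\Gamma_{\sqrt T}=\overline U$.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $F(0)=0$ and $u=0$, and with $s(z)$ as above set $u_\delta=\min\{s,(\delta/2-s)^+\}^\gamma$. This function vanishes near every $z$ with $Q_\delta(z)\subset U$, so it is a $\delta$-solution. It also vanishes on $\Gamma_0$ and has $[u_\delta]_\gamma\le1$. For small $\delta$ its maximum is $(\delta/4)^\gamma$. So the exponent in Theorem \ref{thm:uniform}(2) cannot be increased.
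\end{rem}

\section{Error estimates for approximation schemes}\label{sec:schemes}
Let $\cG\subset\overline U$ be a locally finite mesh. We call $z\in\cG$ an \emph{interior node} if $Q_\delta(z)\subset U$, and a \emph{boundary node} otherwise. A \emph{scheme of width $\delta$} assigns to each interior node $z$ and each mesh function $v$ a number $\mathcal S[v](z)$. We assume:
\begin{enumerate}
\item[(S1)] (Monotonicity.) If $v\ge w$ on $\cG\cap Q_\delta(z)$ and $v(z)=w(z)$, then $\mathcal S[v](z)\le\mathcal S[w](z)$.
\item[(S2)] (Consistency.) For every paraboloid $P$ and interior node $z$,
\[
\big|\mathcal S[P](z)-P_t+F(z,P(z),DP(z),D^2P)\big|\le\kappa\big(1+|P_t|+|DP(z)|+\|D^2P\|\big).
\]
\end{enumerate}
Under (F1) we use the form of consistency assumed in \cite{T}, restricted to paraboloids:
\begin{enumerate}
\item[(S2$'$)] The left-hand side in (S2) is at most $\kappa$.
\end{enumerate}
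Explicit and implicit schemes are both allowed, and no discrete uniform ellipticity is required.

\begin{thm}\label{thm:schemes}
Let $u$ be a bounded solution of \eqref{eq:main} with $[u]_\gamma\le M$. Let $\mathcal S$ satisfy (S1), let $\mathcal S[v]=0$ at all interior nodes, and suppose that
\begin{equation}\label{eq:layer}
|u-v|\le Ms^\gamma\quad\text{on }\cG\cap\Gamma_s,\text{ for every }s\ge\delta .
\end{equation}
\begin{enumerate}
\item Under (F2), (F3) and (S2),
\[
\sup_\cG|u-v|\le CM\big(\delta^{1/(4n+9)}+\kappa^{1/2}\big)^\gamma .
\]
\item Under (F1) and (S2$'$), if $\Omega$ is bounded and $0<\alpha<1/7$, then $\sup_\cG|u-v|\le CM\delta^{\alpha\gamma}+\kappa T$. If in addition $\gamma<1/3$ and $\Omega$ has exterior balls of radius $\bar r$, then
\[
\sup_\cG|u-v|\le CM\delta^\gamma+\kappa T .
\]
\end{enumerate}
The constants depend on the same quantities as in Theorems \ref{thm:degenerate} and \ref{thm:uniform}, respectively.
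\end{thm}

\begin{proof}
By \eqref{eq:layer}, $v$ is bounded. Extend it by $+\infty$ to $\overline U\setminus\cG$; the extension is lower semicontinuous. If a paraboloid $P$ touches it from below on $Q_\delta(z)\subset U$, then $z$ is an interior node, and (S1) gives $\mathcal S[P](z)\ge\mathcal S[v](z)=0$.

Under (S2), it follows that $v$ is a $\delta$-supersolution with defect $\kappa$. We apply Proposition \ref{prop:keydeg} with $\ell=\max\{(\delta/c)^{1/(4n+9)},\kappa^{1/2}\}$; if $\ell>1/2$, then \eqref{eq:layer} alone suffices. Under (F1) and (S2$'$), the function $v+\kappa t$ is a $\delta$-supersolution, and we apply Theorem \ref{thm:onesided}. In each case \eqref{eq:layer} controls the boundary term. The bound on $v-u$ follows in the same way, extending $v$ by $-\infty$.
\end{proof}

\begin{rem}
The schemes of \cite[Section 7]{T} live on $h\zz^n\times h^2\zz$ and have stencil radius $Nh$, with $N>1$. They satisfy (S1) and (S2$'$) with $\delta=Nh$ and $\kappa=Kh$, where $K$ is their consistency constant. Upwind discretizations of a drift term satisfy (S2) with $\kappa=Ch$. This gives Theorem \ref{thm:schemes intro}, whose boundary hypothesis is \eqref{eq:layer}.

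Condition \eqref{eq:layer} holds, with $CM$ in place of $M$, if $v=u$ at the boundary nodes, $v$ has discrete H\"older seminorm at most $M$, and for $s\ge\delta$ each node in $\Gamma_s$ is within parabolic distance $Cs$ of a boundary node. The first two conditions are those imposed in \cite{T}. The third is automatic on the lattice when $N\ge\sqrt n$, as one sees by following a lattice path towards the nearest point of the parabolic boundary.
\end{rem}

\appendix
\section{Proof of Lemma \ref{lem:MA}}
Let $f$ vanish outside $B_R$. By Alexandrov's existence theorem \cite[Theorem 1.6.2]{G}, there is a convex $g\in C(\overline B_{3R})$ that vanishes on $\partial B_{3R}$ and satisfies $|\partial g(E)|=\int_Ef$ for all Borel sets $E\subset B_{3R}$. Alexandrov's maximum principle \cite[Theorem 1.4.2]{G} gives $|g|\le CR(\int f)^{1/m}$. So $g$ has Lipschitz constant at most $C(\int f)^{1/m}$ in $B_{2R}$. We replace $g$ by the supremum of its supporting affine functions at points of $B_{2R}$, and subtract the value at $0$.

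Let $K,l,D,s$ be as in the statement. We may assume $D|K|>0$, so that $K\subset\overline B_R$. By John's lemma, $K$ contains $z+\mathcal E$, where $\mathcal E$ is an ellipsoid centered at $0$ with $|\mathcal E|\ge m^{-m}|K|$. If $\zeta\in z+\frac12\mathcal E$, $\xi\in\partial(g-l)(\zeta)$ and $e\in\mathcal E$, then
\[
s\ge(g-l)(\zeta+e/2)\ge\xi\cdot e/2 .
\]
Thus $\xi\in2s\,\mathcal E^\circ$, where $\mathcal E^\circ$ is the polar ellipsoid. It follows that
\[
2^{-m}D|\mathcal E|\le|\partial g(z+\tfrac12\mathcal E)|\le(2s)^m|\mathcal E^\circ|=(2s)^m|B_1|^2/|\mathcal E| ,
\]
which gives $D|K|^2\le Cs^m$. \qed

\end{document}
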